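\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}
\title{A finitely presented, locally indicable group with no faithful action by $C^1$ diffeomorphisms of any compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} By Thurston's stability theorem, germs of $C^1$ diffeomorphisms tangent to the identity form a locally indicable group. We show that the converse fails in all dimensions at once, both locally and globally. More precisely, we construct a non-solvable, finitely presented, locally indicable group $\Gamma$ such that every $C^1$ action of $\Gamma$ on a compact manifold or on the open interval, and every representation of $\Gamma$ by germs of $C^1$ diffeomorphisms of $(\R^d,0)$, has cyclic image. Moreover, we give an explicit finitely generated, bi-orderable group of derived length three with no faithful $C^1$ action on any compact manifold.

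\medskip
\noindent{\bf MSC-class:} 37C85, 57S25, 20F60, 20F16.

\section*{Introduction}

A group is {\em locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. Let $\mathcal G_d$ be the group of germs of $C^1$ diffeomorphisms of $\R^d$ fixing the origin. Thurston \cite{Th} proved that the germs with trivial derivative form a locally indicable subgroup of $\mathcal G_d$. Consequently, $\Diff^1_+([0,1])$ is locally indicable, as is the group of $C^1$ diffeomorphisms of a ball that are trivial near the boundary.

Navas \cite{Na} showed that the converse fails for the interval: if $\mathbb F_2\subset\mathrm{SL}(2,\Z)$ is free of rank two, then $\mathbb F_2\ltimes\Z^2$ does not embed into $\Diff^1_+(]0,1[)$. Solvable examples for the closed interval were found by Bonatti, Monteverde, Navas and Rivas \cite{BMNR}, and further obstructions appear in \cite{Ca,BLT,GR}. These results are one-dimensional. For instance, $\mathbb F_2\ltimes\Z^2$ acts faithfully and analytically on the projective plane. The cases of germs and of higher dimensions are both proposed in \cite{Na} (see also \cite[Problem 1.6]{MT}). We settle them with a single group. Throughout, manifolds may have boundary, and no orientation or measure is assumed to be preserved.

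\medskip
\noindent{\bf Theorem A.} {\em There is a finitely presented, locally indicable group $\Gamma$, containing $\mathbb F_2\ltimes\Z^2$, such that every homomorphism from $\Gamma$ into one of the following groups has cyclic image:

\noindent $(i)$ $\Diff^1(M)$, where $M$ is any compact manifold;

\noindent $(ii)$ $\mathcal G_d$, for any $d\geq1$;

\noindent $(iii)$ $\Diff^1(]0,1[)$.}
\medskip

Cyclic images cannot be avoided, since $\Gamma$ maps onto $\Z$. The regularity cannot be lowered to bi-Lipschitz (see \S\ref{gamma}). Nor can one allow all non-compact manifolds, because every finitely generated group is the deck group of a covering of a closed surface. Part $(iii)$ is deduced from Navas' theorem; the new content lies in $(i)$ and $(ii)$.

The previous examples that we know of in arbitrary dimension come from property (T) and the Zimmer program. Fisher and Silberman \cite{FS} constructed torsion-free groups with no nontrivial smooth volume-preserving actions on compact manifolds. By Brown, Damjanovi\'c and Zhang \cite{BDZ}, who build on \cite{BFH}, a group containing $\mathrm{SL}(n,\Z)$ for all $n$ has no faithful $C^1$ action on a compact manifold. An infinite Kazhdan subgroup is incompatible with both local indicability and amenability. In contrast, the obstruction behind $(i)$ is already present in a solvable group.

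Let $H(\Z^2)$ be the Heisenberg group with generators $x_\alpha,y_\alpha$ ($\alpha\in\Z^2$) and $z$, where $[x_\alpha,y_\alpha]=z$ and all other pairs of generators commute. The group $\Z^2$ acts on it by translating the indices. The semidirect product is a variant of the center-by-metabelian groups of P.~Hall \cite{Ha}.

\medskip
\noindent{\bf Theorem B.} {\em The group $G=\Z^2\ltimes H(\Z^2)$ is finitely generated, bi-orderable, and solvable of derived length three. In every $C^1$ action of $G$ on a compact manifold, $z$ acts trivially. Moreover, $G$ embeds into a finitely presented bi-orderable group.}
\medskip

The derived length is optimal. Indeed, finitely generated torsion-free metabelian groups are linear in characteristic zero \cite{Re}, so they act faithfully on real projective spaces. Exponential growth is also necessary, since left-orderable groups of subexponential growth act faithfully by $C^1$ diffeomorphisms of the interval \cite{KMST}.

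Like the proof in \cite{Na}, which goes back to Cantwell and Conlon \cite{CC}, the proof of Theorem B plays exponential growth against small distortion. In place of the order of the interval, we use an entropy estimate to show that a random product of $N$ of the $x_\alpha^{\pm1}$ has distortion at most $e^{\varepsilon N}$. This is in the spirit of Ledrappier's invariance principle \cite{Le} and its use in \cite{BDZ}, though the argument here is elementary. For germs, we combine the displacement estimates of \cite{Th,Mc,BMNR} with an iteration on shrinking balls, reminiscent of \cite{Gh}, that takes place in Thompson's group $F$.

We do not know whether Theorem B holds with $\Z$ in place of $\Z^2$, or whether $\Gamma$ can be chosen bi-orderable.

\section{The groups and their actions by homeomorphisms}

We use the following facts on Thompson's group $F$ of dyadic piecewise affine homeomorphisms of $[0,1]$ (see \cite{CFP}). It is finitely presented. Its commutator subgroup is simple and consists of the elements that are trivial near both endpoints. It acts transitively on the set $D$ of dyadic numbers of $]0,1[$ and on increasing pairs in $D$, and the stabilizer of $1/2$ is isomorphic to $F\times F$. We bi-order $F$ by declaring $f$ positive if $f(q)>q$ just to the left of the supremum of its support.

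Recall also that a nontrivial finitely generated bi-ordered group has a nonzero non-decreasing homomorphism to $\R$, and that local indicability is stable under extensions.

\subsection{Heisenberg groups}\label{heis}

For a set $X$, define $H(X)$ as above, with indices in $X$. For a finitely supported $u\colon X\to\Z$, put $x^u=\prod x_\alpha^{u(\alpha)}$, and define $y^u$ likewise. Each element of $H(X)$ is uniquely of the form $x^uy^vz^k$, and
\begin{equation}\label{comm}
[x^u,y^v]=z^{\langle u,v\rangle},\qquad \langle u,v\rangle=\sum_\alpha u(\alpha)v(\alpha).
\end{equation}
If a bi-ordered group $Q$ acts on $X$ preserving a total order, then $Q\ltimes H(X)$ is bi-orderable. Indeed, give a nonzero $u$ the sign of its value at the largest point of its support, and look successively at the $Q$-coordinate, $u$, $v$ and $k$.

This applies to $G$, which is generated by $x=x_{(0,0)}$, $y=y_{(0,0)}$ and the translations $t=(1,0)$ and $s=(0,1)$. The quotient of $G$ by the central subgroup $\langle z\rangle$ is metabelian, whereas $G$ is not.

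It also applies to $\hat G=Q\ltimes H(D\times D)$, where $Q=F\times F$ and $D\times D$ is ordered lexicographically. If $f\in F$ moves $1/2$, then $\langle f\rangle\times\langle f\rangle$ acts freely on the orbit of $o=(1/2,1/2)$. Hence $\hat G$ contains $G$, with the same element $z$.

The group $\hat G$ is finitely presented, by the argument of \cite{Co}. The stabilizer $Q_o$ is finitely generated and has nine double cosets in $Q$. Add to a finite presentation of $Q$ the generators $x,y,z$ and these relations: $z$ is central; $[x,y]=z$; both $x$ and $y$ commute with the generators of $Q_o$; and
$$[x,gxg^{-1}]=[y,gyg^{-1}]=[x,gyg^{-1}]=1$$
for one $g$ in each nontrivial double coset. Then $x_{g(o)}=gxg^{-1}$ and $y_{g(o)}=gyg^{-1}$ are well defined and satisfy the relations of $H(D\times D)$. So this is a presentation of $\hat G$, and the algebraic assertions of Theorem B are proved.

\subsection{An amalgam of Thompson's group}\label{amalgam}

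Consider the free nilpotent group of class two on $u_1,u_2$, and put $c=[u_1,u_2]$. Let $P$ be its extension by an infinite cyclic group $\langle h\rangle$, where
$$hu_1h^{-1}=u_1^5u_2^3,\qquad hu_2h^{-1}=u_1^3u_2^2 .$$
The corresponding matrix $A$ has determinant $1$ and satisfies $A+A^{-1}=7\,\mathrm{Id}$. In particular, $h$ commutes with $c$. The group $P$ is polycyclic, hence finitely presented. We bi-order it by looking at the exponent of $h$, then at the value of an eigenform of $A$ on the exponents of $u_1,u_2$, and finally at the exponent of $c$. (The eigenvalues of $A$ are positive and irrational.)

Identify $c$ and $h$ with positive elements of $F$ supported in $]1/4,1/2[$ and $]1/2,3/4[$, respectively, and set
$$K=F*_{\langle c,h\rangle}P .$$
This group is finitely presented. The orders of $F$ and $P$ agree on $\langle c,h\rangle\simeq\Z^2$. Part (a) below is essentially known (see \cite{Ho}).

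\begin{claim}\label{tree}
(a) A group acting without inversions on a tree, with locally indicable vertex stabilizers and cyclic (possibly trivial) edge stabilizers, is locally indicable.

\noindent (b) The group $K$ is locally indicable.
\end{claim}

\noindent{\em Proof.} In both cases, a nontrivial finitely generated subgroup $W$ is the fundamental group of a finite graph of groups. The edge groups are finitely generated, hence so are the vertex groups. If the graph has a cycle, then $W$ maps onto $\Z$. So assume that it is a tree.

Choose a nonzero homomorphism $\chi_V\colon V\to\R$ for each nontrivial vertex group $V$. In case (b), the vertex groups inherit bi-orders from $F$ and $P$ that agree on the edge groups, and we take $\chi_V$ non-decreasing. The restrictions of $\chi_V$ and $\chi_{V'}$ to a common edge group are linearly dependent. This is clear in case (a). In case (b), two independent homomorphisms would take opposite signs on some element, which is impossible if both are non-decreasing.

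Thus each edge imposes at most one linear condition on real numbers $a_V$ for the maps $a_V\chi_V$ to define a homomorphism on $W$. An edge adjacent to a trivial vertex group imposes none. The remaining edges are fewer than the nontrivial vertex groups, so there is a nonzero solution. \hfill$\square$

\subsection{The group $\Gamma$}\label{gamma}

Fix a free subgroup $\mathbb F_2$ of rank two and finite index in $\mathrm{SL}(2,\Z)$, and let
$$\Lambda_0=\hat G\times K\times(\mathbb F_2\ltimes\Z^2).$$
This group is finitely presented and locally indicable. Choose nontrivial generators $g_1,\dots,g_k$ that include $c$ and the element $e=(1,0)$ of the last factor $\Z^2$. Put
$$\Lambda_1=\langle \Lambda_0,t_1,\dots,t_k\mid t_izt_i^{-1}=g_i\rangle,\qquad \Lambda_2=\Lambda_1*\langle t_{k+1}\rangle .$$
Both groups are locally indicable by Claim \ref{tree}(a).

Killing $\Lambda_0$ defines a retraction of $\Lambda_2$ onto the free group $E$ with basis $t_1,\dots,t_{k+1}$. Let $t_0=t_{k+1}zt_{k+1}^{-1}$. Since $\Lambda_1$ and $t_{k+1}\Lambda_1t_{k+1}^{-1}$ generate their free product, $t_0,\dots,t_k$ is also a basis of a free group. We may therefore form the finitely presented HNN extension
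$$\Gamma=\langle\Lambda_2,\tau\mid \tau t_i\tau^{-1}=t_{i+1},\ 0\le i\le k\rangle .$$

\begin{claim}\label{Gam}
The group $\Gamma$ is locally indicable and $\Lambda_0\subset[\Gamma,\Gamma]$. A homomorphism defined on $\Gamma$ that kills one of $z,c,e$ has cyclic image.
\end{claim}

\noindent{\em Proof.} All the $g_i$ and $t_i$ are conjugate to the commutator $z$. This gives the assertions other than local indicability.

Let $\Gamma_j$ be generated by the subgroups $\tau^i\Lambda_2\tau^{-i}$, $0\le i\le j$. Every finitely generated subgroup of the kernel of the $\tau$-exponent $\Gamma\to\Z$ is conjugate into some $\Gamma_j$. So it suffices to show that each $\Gamma_j$ is locally indicable. We have $\Gamma_0=\Lambda_2$ and $\Gamma_{j+1}=\Lambda_2*_E\tau\Gamma_j\tau^{-1}$. The retraction $\Lambda_2\to E$ extends to a retraction $\Gamma_{j+1}\to\tau\Gamma_j\tau^{-1}$. Its kernel acts on the Bass--Serre tree with trivial edge stabilizers, and its vertex stabilizers embed into $\Lambda_2$. We conclude by Claim \ref{tree}(a) and induction. \hfill$\square$

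\medskip
Being countable and locally indicable, $\Gamma$ acts faithfully on $[0,1]$ by increasing homeomorphisms. By \cite[Th\'eor\`eme D]{DKN}, these may be taken bi-Lipschitz. Letting them act on the radial coordinate of a spherical shell in a chart, we obtain a faithful bi-Lipschitz action of $\Gamma$ on every manifold of positive dimension.

\section{Preparation arguments: distortion of random products}\label{prep}

Fix a $C^1$ action of $G$ on a compact Riemannian manifold $M$ of dimension $d\ge1$. Let $\dist$ be the minimum of $1$ and the Riemannian distance. There is a constant $C_M$ such that, for $0<\rho\le1$, one can partition $M$ into at most $C_M\rho^{-d}$ sets of diameter at most $\rho$.

If $\sigma_1,\dots,\sigma_d$ are the singular values of $Dg(q)$, put
$$\Delta(g,q)=\Big(\sum_i\log^2\sigma_i\Big)^{1/2},\qquad \ell(g)=\max_q\Delta(g,q).$$
The inner products on $T_qM$ form the symmetric space $\mathrm{GL}(d,\R)/\mathrm O(d)$, which is complete, simply connected and non-positively curved \cite[II.10]{BH}. With the appropriate normalization, the distance between the pull-backs of the metric under $f$ and $g$ is $\Delta(gf^{-1},f(q))$. Hence $\ell$ is subadditive. Moreover, $\Delta(g^{-1},g(q))=\Delta(g,q)$, and $g$ is $e^{\ell(g)}$-Lipschitz. Fix $C\ge1$ bounding $\ell$ on $s,t,x,y$.

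Let $b$ be a positive integer and $B=\{0,\dots,b-1\}^2$. If $w\in\{-1,0,1\}^B$ is supported on the $j$-th horizontal line, with values $w_0,\dots,w_{b-1}$, then
$$x^w=s^j(x^{w_0}t)\cdots(x^{w_{b-1}}t)\,t^{-b}s^{-j},$$
so $\ell(x^w)\le5Cb$. Therefore $\ell(x^w)\le5Cb^2$ for every $w\in\{-1,0,1\}^B$. For $a,a'\in\{0,1\}^B$, set
$$\Psi(a,a',q)=\Delta\big(x^{a-a'},x^{a'}(q)\big)\in[0,5Cb^2].$$

\begin{claim}\label{conc}
If $a,a'$ are independent and uniform in $\{0,1\}^B$, then $\E\,\Psi(a,a',q)\le8Cb^{3/2}$ for every $q\in M$.
\end{claim}

\noindent{\em Proof.} We use the standard barycenter argument for concentration in non-positive curvature. Let $\Phi(a)$ be the inner product on $T_qM$ pulled back under $x^a$. Then $\Psi(a,a',q)$ is the distance between $\Phi(a)$ and $\Phi(a')$. Changing $a$ on one horizontal line moves $\Phi(a)$ by at most $5Cb$.

Let $\Phi_0$ be the barycenter of $\Phi(a)$, and let $Y=\exp_{\Phi_0}^{-1}\Phi(a)$, so that $\E Y=0$. The map $\exp_{\Phi_0}^{-1}$ is $1$-Lipschitz and preserves distances to $\Phi_0$. The Efron--Stein inequality \cite{BLM}, applied to the $b$ independent lines, gives $\E|Y|^2\le\frac b2(5Cb)^2$. Hence $\E\Psi\le2\,\E|Y|\le8Cb^{3/2}$. \hfill$\square$

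\medskip
Choose $r\in\,]0,1/2[$, depending on $b$, so that on each ball of radius $2r$ the finitely many continuous functions $\Psi(a,a',\cdot)$ and $\Delta(x^w,\cdot)$, $w\in\{-1,0,1\}^B$, vary by at most $1$. We require the same with $y$ in place of $x$.

For $\lambda\ge0$, say that $g$ is {\em $\lambda$-tame at $q$} if
$$\dist(g(q'),g(q))\le e^\lambda\dist(q',q)\quad\text{whenever}\quad\dist(q',q)\le re^{-\lambda},$$
and the same holds for $g^{-1}$ at $g(q)$. This property persists when $\lambda$ increases. The following facts are immediate:

\smallskip
\noindent -- if $f$ is $\lambda$-tame at $q$ and $g$ is $\lambda'$-tame at $f(q)$, then $gf$ is $(\lambda+\lambda')$-tame at $q$;

\noindent -- every $g$ is $\ell(g)$-tame at every point;

\noindent -- for $w\in\{-1,0,1\}^B$, the map $x^w$ is $(\Delta(x^w,q)+1)$-tame at $q$.
\smallskip

Now let $m=b^3$ and $n\ge m$. Consider the rectangle
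$$\Omega=\{0,\dots,nb-1\}\times\{0,\dots,mb-1\},\qquad N=|\Omega|=nmb^2 .$$
Put $\kappa=34\,C^{3/2}d^{1/2}$, which does not depend on $b$.

\begin{claim}\label{main}
Let $n$ be large enough, let $p\in M$, and let $a,a'$ be independent and uniform in $\{0,1\}^\Omega$. With probability at least $1/2$, the map $x^{a-a'}$ is $2\kappa b^{-1/2}N$-tame at $p$. The same holds for $y^{a-a'}$.
\end{claim}

\noindent{\em Proof.} The two cases are identical, and we treat the first. Cut $\Omega$ into $m$ horizontal strips of height $b$, numbered from $0$ to $m-1$. Let $\omega_j$ be the restriction of $(a,a')$ to the $j$-th strip, and let $g_j$ be the corresponding factor of $x^{a-a'}$. The $g_j$ commute. For a set $J$ of strips, put $g_J=\prod_{j\in J}g_j$.

\smallskip
{\em Ordering the strips.} Partition $M$ into sets of diameter at most $re^{-7Cb^2n}$. For large $n$, we can arrange that the logarithm of their number is at most $\mathcal H=8dCb^2n$. Let $Z_J$ be the piece containing $g_J(p)$. Write $I(\cdot\,;\cdot)$ for mutual information; all the random variables here take finitely many values. Since the $\omega_j$ are independent,
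$$\sum_{j\in J}I(\omega_j;Z_J)\le I\big((\omega_j)_{j\in J};Z_J\big)\le\mathcal H .$$
Starting from the set $J_m$ of all strips, we can thus choose successively $j_k\in J_k$ and $J_{k-1}=J_k\setminus\{j_k\}$ so that
\begin{equation}\label{info}
I(\omega_{j_k};Z_{J_k})\le\mathcal H/k .
\end{equation}
These choices are not random. We have $x^{a-a'}=g_{j_m}\cdots g_{j_1}$, and we will estimate the tameness of $g_{j_k}$ at $g_{J_{k-1}}(p)$.

\smallskip
{\em One strip.} Fix $k$, and write $j=j_k$ and $Z=Z_{J_k}$. The strip is a union of $n$ translates of $B$, so we may view $\omega_j$ as a list $(a_0,a_0',\dots,a_{n-1},a'_{n-1})$ of independent uniform elements of $\{0,1\}^B$. With $S=s^b$, $T=t^b$ and $w_i=a_i-a_i'$, we have
\begin{equation}\label{strip}
g_j=S^j(x^{w_0}T)\cdots(x^{w_{n-1}}T)\,T^{-n}S^{-j}.
\end{equation}
Put
$$W_i=S^j(x^{w_0}T)\cdots(x^{w_{i-1}}T)\,x^{a_i},\qquad q_i=W_i^{-1}\big(g_{J_k}(p)\big).$$
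Equivalently,
$$q_i=x^{-a_i'}\,T\,(x^{w_{i+1}}T)\cdots(x^{w_{n-1}}T)\,T^{-n}S^{-j}\big(g_{J_{k-1}}(p)\big).$$
The second formula shows that $a_i$ is independent of $(a_i',q_i)$. It also shows that, when (\ref{strip}) is applied to $g_{J_{k-1}}(p)$, the factor $x^{w_i}$ is applied at the point $x^{a_i'}(q_i)$. The values of $\ell$ on the powers of $S$ and $T$ in (\ref{strip}) add up to at most $4Cbn$. Hence $g_j$ is $\lambda_k$-tame at $g_{J_{k-1}}(p)$, where
$$\lambda_k=4Cbn+\sum_{i=0}^{n-1}\big(\Psi(a_i,a_i',q_i)+1\big).$$

Let $\xi_i=(a_0,a_0',\dots,a_{i-1},a_{i-1}',a_i)$. The map $W_i$ depends only on $\xi_i$, and $\ell(W_i)\le7Cb^2n$. Mark a point in each piece of the partition, and let $\tilde q_i$ be the image under $W_i^{-1}$ of the point marked in $Z$. Then $\tilde q_i$ is a function of $(Z,\xi_i)$, and $\dist(q_i,\tilde q_i)\le r$.

Set $I_i=I\big(a_i';(Z,\xi_i)\big)$. Since $a_i'$ is independent of $\xi_i$, this equals the conditional information $I(a_i';Z\mid\xi_i)$. The chain rule and (\ref{info}) give
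$$\sum_iI_i\le\mathcal H/k .$$
By Pinsker's inequality \cite{BLM}, the law of $(a_i',\tilde q_i)$ is within $\sqrt{I_i/2}$ of the product of its marginals, in total variation. Let $\bar\Psi(\cdot,\cdot)$ be the average of $\Psi$ over its first variable. Using the independence of $a_i$, the choice of $r$, and Claim \ref{conc}, we obtain
\begin{align*}
\E\,\Psi(a_i,a_i',q_i)=\E\,\bar\Psi(a_i',q_i)&\le\E\,\bar\Psi(a_i',\tilde q_i)+1\\
&\le8Cb^{3/2}+5Cb^2\sqrt{I_i/2}+1 .
\end{align*}
By the Cauchy--Schwarz inequality, $\sum_i\sqrt{I_i/2}\le2bn\sqrt{dC/k}$. Therefore
$$\E\lambda_k\le14Cb^{3/2}n+10\,C^{3/2}d^{1/2}b^3n/\sqrt k .$$

\smallskip
{\em Conclusion.} The map $x^{a-a'}$ is $(\sum_k\lambda_k)$-tame at $p$. Since $m=b^3$,
$$\E\sum_{k=1}^m\lambda_k\le14Cb^{3/2}nm+20\,C^{3/2}d^{1/2}b^3n\sqrt m\le\kappa b^{-1/2}N .$$
The claim follows from Markov's inequality. \hfill$\square$

\section{Smooth rigidity}

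\subsection{The case of compact manifolds}\label{compact}

We keep the notation of \S\ref{prep}. Fix $p\in M$, and fix $b$ so large that $18d\kappa b^{-1/2}\le1/4$. We will let $n$ tend to infinity. Put
$$\lambda=2\kappa b^{-1/2}N,\qquad\rho=e^{-9\lambda},$$
so that $\rho^{-d}\le e^{N/4}$.

By Claim \ref{main}, there is $a'\in\{0,1\}^\Omega$ such that $x^{a-a'}$ is $\lambda$-tame at $p$ for at least $2^{N-1}$ values of $a$. Partition $M$ into sets of diameter at most $\rho$. By the pigeonhole principle, there is a set $\mathcal A$ of such values for which the points $x^{a-a'}(p)$ lie in a single piece, and
$$|\mathcal A|\ge2^{N-1}C_M^{-1}e^{-N/4}>2^{N/2}$$
for large $n$. Let $\mathcal B\subset\{0,1\}^\Omega$ be a set obtained in the same way for $y$. Define
$$\mathcal K=\big\{\langle u,v\rangle:\ u\in\mathcal A-\mathcal A,\ v\in\mathcal B-\mathcal B\big\}.$$
This is a symmetric set of integers contained in $[-N,N]$.

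\begin{claim}\label{small}
For large $n$, the set $\mathcal K$ generates $\Z$, and $\dist(z^k(p),p)\le16e^{-\lambda}$ for all $k\in\mathcal K$.
\end{claim}

\noindent{\em Proof.} If a prime divided every element of $\mathcal K$, then $\mathcal A-\mathcal A$ and $\mathcal B-\mathcal B$ would span orthogonal subspaces modulo this prime. One of them would have dimension at most $N/2$. But an affine subspace of dimension $j$ projects injectively onto some $j$ coordinates, so it contains at most $2^j$ vectors with entries in $\{0,1\}$. (This observation is usually attributed to Odlyzko.) This contradicts $|\mathcal A|,|\mathcal B|>2^{N/2}$.

Now let $a_1,a_2\in\mathcal A$, and suppose that $\dist(q,p)\le\delta$, where $\rho\le\delta$ and $2e^{2\lambda}\delta\le r$. Tameness of $x^{a_1-a'}$ gives
$$\dist\big(x^{a_1-a'}(q),x^{a_2-a'}(p)\big)\le e^\lambda\delta+\rho\le2e^\lambda\delta\le re^{-\lambda}.$$
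Tameness of $x^{a_2-a'}$ then gives $\dist(x^{a_1-a_2}(q),p)\le2e^{2\lambda}\delta$. The same holds for $y$ and $\mathcal B$. For large $n$ we have $16e^{8\lambda}\rho=16e^{-\lambda}\le r$. So we may apply this estimate to the four factors of the commutator (\ref{comm}) in turn, starting with $\delta=\rho$. \hfill$\square$

\medskip
Write $1$ as a sum of elements of $\mathcal K$. Take the terms one at a time, choosing a positive term when the partial sum is at most $0$ and a negative one when it is at least $2$, and stop on reaching $1$. All partial sums stay in $[-N,N]$. After erasing loops, we get integers $0=j_0,j_1,\dots,j_l=1$ in $[-N,N]$, with $l\le2N$ and $j_{i+1}-j_i\in\mathcal K$.

If $j=k^2+k'$ with $0\le k'\le2k$, then $z^j=[x^k,y^k][x^{k'},y]$. Hence $\ell(z^j)\le10C\sqrt N$ for $|j|\le N$. Claim \ref{small} now yields
$$\dist(z(p),p)\le\sum_{i<l}e^{\ell(z^{j_i})}\,\dist\big(z^{j_{i+1}-j_i}(p),p\big)\le32N\exp\big(10C\sqrt N-2\kappa b^{-1/2}N\big).$$
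The right-hand side tends to $0$ as $n\to\infty$, so $z(p)=p$. Since $p$ was arbitrary, Theorem B is proved. Part $(i)$ of Theorem A follows from Claim \ref{Gam}.

\subsection{The case of germs}

Consider a homomorphism $\Gamma\to\mathcal G_d$. The group $\mathrm{GL}(d,\R)$ acts faithfully on $\R\mathrm P^d$. By \S\ref{compact}, the derivative at the origin thus has cyclic image on $\Gamma$, so it is trivial on $K\subset[\Gamma,\Gamma]$. In view of Claim \ref{Gam}, it suffices to prove that $c$ is trivial whenever $K$ acts by germs tangent to the identity.

The relations of $P$ will show that $c$ is extremely close to the identity where $h$ is close to it. The relations of $F$ will then transfer this bound back to $h$. Each round shrinks the domain, and the point is to make these losses summable.

\smallskip
Let $\iota\colon[0,1]\to[1/8,7/8]$ be the increasing homeomorphism that is the identity on $[1/4,3/4]$ and has slope $1/2$ elsewhere. Conjugating by $\iota$ and extending by the identity defines a homomorphism $\phi\colon F\to[F,F]$ that fixes $c$ and $h$.

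Take a finite presentation $\langle\Sigma\mid R\rangle$ of $F$ with $c,h\in\Sigma$. As $[F,F]$ is simple, for each $\sigma\in\Sigma$ we can represent $\phi(\sigma)$ by a word $w_\sigma$ that is a product of conjugates of $c^{\pm1}$. Erasing all letters $c^{\pm1}$ from $w_\sigma$ leaves a freely trivial word. We add the relators $w_h^{-1}h$ and $w_hh^{-1}$ to $R$.

Let $\psi$ be the endomorphism of the free group on $\Sigma$ that fixes $c$ and $h$ and sends every other $\sigma$ to $w_\sigma$. It lifts $\phi$. So for each $\varrho\in R$, we can write $\psi(\varrho)$ as a product of conjugates of elements of $R^{\pm1}$. Let $L\ge2$ bound the unreduced lengths of these products and of the words $w_\sigma$.

Write $B_r$ for the closed ball of radius $r$ about the origin, and let $\eta>0$ be small. Conjugate the germs by a homothety of large ratio, and cut them off to the identity between $B_3$ and the complement of $B_4$. In this way, the elements of $\Sigma\cup\{u_1,u_2\}$ are represented by diffeomorphisms of $\R^d$ such that each of them, and each inverse, satisfies
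$$|f-\mathrm{id}|\le\eta,\qquad\|Df-\mathrm{Id}\|\le\eta$$
everywhere. Moreover, any finite list of relations of $K$, prescribed in advance, holds on $B_2$. We prescribe those in $R$, and those expressing $c^{\pm1}$ and $h^{\pm1}u_ih^{\mp1}$ as words in $u_1,u_2$. From now on, a word denotes the corresponding diffeomorphism of $\R^d$.

\begin{claim}\label{hyp}
For $\eta$ small enough, the following holds. If $r\le2$ and $h^{\pm1}$ move the points of $B_r$ by at most $\delta$, then for each integer $n$ with $0\le n\delta\le r$, the maps $c^{\pm1}$ move the points of $B_{r-n\delta}$ by at most $2^{-n}$.
\end{claim}

\noindent{\em Proof.} Put $v_i(q)=u_i(q)-q$, $v=(v_1,v_2)$ and $|v|=\max(|v_1|,|v_2|)$. The $v_i$ are $\eta$-Lipschitz. By induction on the length, a fixed word $w$ in $u_1,u_2$ with exponent sums $k_1,k_2$ satisfies
\begin{equation}\label{lin}
w(q)-q=k_1v_1(q)+k_2v_2(q)+O(\eta|v(q)|),
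\end{equation}
where the implied constant depends only on $w$. In particular, $|c^{\pm1}(q)-q|\le|v(q)|$ on $B_2$.

Let $w_i^\pm$ be the word expressing $h^{\pm1}u_ih^{\mp1}$. For $q\in B_2$,
$$v_i(h^{\mp1}(q))=h^{\mp1}(w_i^\pm(q))-h^{\mp1}(q)=w_i^\pm(q)-q+O(\eta|v(q)|).$$
Since $A+A^{-1}=7\,\mathrm{Id}$, equation (\ref{lin}) gives
$$v(h(q))+v(h^{-1}(q))=7v(q)+O(\eta|v(q)|).$$
So $|v|$ is at least $2|v(q)|$ at one of the points $h^{\pm1}(q)$. Starting in $B_{r-n\delta}$, we can repeat this step $n$ times without leaving $B_r$. As $|v|\le1$ everywhere, we get $|v|\le2^{-n}$ on $B_{r-n\delta}$. \hfill$\square$

\medskip
Define
$$\delta_j=\eta L^{-4j},\qquad r_0=2,\qquad r_{j+1}=r_j-\sqrt{\delta_j}-L\delta_j .$$
For small $\eta$, all the $r_j$ exceed $1$.

\begin{claim}\label{iter}
For $\eta$ small enough and every $j\ge0$, the maps $\psi^j(\varrho)$, $\varrho\in R$, fix $B_{r_j}$ pointwise, and the maps $\psi^j(\sigma)^{\pm1}$, $\sigma\in\Sigma$, move its points by at most $\delta_j$.
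\end{claim}

\noindent{\em Proof.} This holds for $j=0$. Assume it for $j$, and let $q\in B_{r_{j+1}}$. When a word of length at most $L$ in the maps $\psi^j(\sigma)^{\pm1}$ is applied to $q$ letter by letter, all intermediate points lie in $B'=B_{r_j-\sqrt{\delta_j}}$. Now $\psi^{j+1}(\varrho)=\psi^j(\psi(\varrho))$ is such a word, written as a product of conjugates of maps $\psi^j(\varrho')^{\pm1}$ with $\varrho'\in R$. These maps fix $B'$ pointwise, so $\psi^{j+1}(\varrho)$ fixes $q$.

Since $\psi^j(h)=h$, Claim \ref{hyp} shows that $c^{\pm1}$ move the points of $B'$ by at most $2^{1-\theta}$, where $\theta=\delta_j^{-1/2}=L^{2j}/\sqrt\eta$. Each $\psi^j(\sigma)^{\pm1}$ is a word of length at most $L^j$ in $\Sigma$, hence is $2^{L^j}$-Lipschitz on $\R^d$.

Apply $w_\sigma^{\pm1}$, as a word in these maps, to $q$, and recall that $\psi^j(c)=c$. Compare the successive points with those obtained by erasing the letters $c^{\pm1}$; the latter sequence ends at $q$. Each erased letter adds at most $2^{1-\theta}$ to the distance between the two sequences. Each other letter multiplies this distance by at most $2^{L^j}$. Consequently,
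$$\big|\psi^j(w_\sigma)^{\pm1}(q)-q\big|\le L\,2^{L^{j+1}+1-\theta}\le L\,2^{-\theta/2}\le L^{-4}\theta^{-2}=\delta_{j+1}.$$
The last two inequalities hold for all $j$ once $\eta$ is small enough in terms of $L$.

This is the required bound for $\sigma\ne c,h$. It also applies to $h$, because the two added relators give $h^{\pm1}(q)=\psi^j(w_h)^{\pm1}(q)$. For $c$, we already have the better bound $2^{1-\theta}$. \hfill$\square$

\medskip
Since $\psi^j(c)=c$ and $\delta_j\to0$, Claim \ref{iter} shows that $c$ is the identity on $B_1$. This proves part $(ii)$ of Theorem A.

\subsection{The case of the open interval}

Finally, let $\Gamma$ act on $]0,1[$ by $C^1$ diffeomorphisms. The subgroup $\mathbb F_2\ltimes\Z^2$ lies in $[\Gamma,\Gamma]$, so it preserves orientation. By \cite[Theorem A]{Na}, its action has a nontrivial kernel. As $\mathbb F_2$ acts faithfully on $\Z^2$, taking commutators with $\Z^2$ shows that this kernel meets $\Z^2$ nontrivially. As $\mathbb F_2$ preserves no line, the kernel contains a finite-index subgroup of $\Z^2$. The group $\Diff^1_+(]0,1[)$ is torsion-free, so $e$ acts trivially. By Claim \ref{Gam}, the image of $\Gamma$ is cyclic, and Theorem A is proved.

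\end{document}
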